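\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\sdepth}{sdepth}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\rk}{rk}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\un}{\underline}

\begin{document}

\title[Stanley's conjecture for monomial ideals]{Stanley's conjecture fails for monomial ideals and their powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that Stanley's inequality $\sdepth\geq\depth$ fails for monomial ideals, and by an arbitrarily large factor. For every $\varepsilon>0$, there is a monomial ideal $I$ with $\sdepth(I^s)<\varepsilon\depth(I^s)$ for all $s\geq1$, and the same is true for quotient rings. We also construct a graph $G$ with a Cohen--Macaulay edge ideal of regularity three, such that both $S/I(G)$ and the cover ideal of $G$ violate the inequality. This graph disproves Garsia's conjecture on Cohen--Macaulay posets. Finally, we disprove Herzog's conjecture that $\sdepth(I)\geq\sdepth(S/I)$.
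\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Fix a field $\K$ and a polynomial ring $S=\K[x_1,\ldots,x_n]$, and let $M$ be a nonzero quotient of two monomial ideals of $S$. A \emph{Stanley decomposition} of $M$ is a finite direct sum of vector spaces
$$M=u_1\K[Z_1]\oplus\cdots\oplus u_m\K[Z_m],$$
where $u_i$ is a monomial, $Z_i$ is a set of variables and $u_i\K[Z_i]$ is free over $\K[Z_i]$. The \emph{Stanley depth} $\sdepth(M)$ is the largest value of $\min_i|Z_i|$ over all such decompositions. Stanley \cite{st} conjectured in 1982 that
\[
\sdepth(M)\geq\depth(M).\tag{$\dagger$}\label{dag}
\]

A graph $G$ on the variables has an edge ideal $I(G)$ and a cover ideal $J(G)$. The regularity of the powers of $I(G)$ is now well understood. Minh's conjecture $\reg(I(G)^{(s)})=\reg(I(G)^s)$ was verified for unicyclic graphs by Seyed Fakhari \cite{sf3}, and it has recently been proved for all graphs \cite{crs,ch,dm}. It is much less clear how far the regularity and depth of $I(G)$ itself can be certified combinatorially. The usual tool, which also drives \cite{sf3}, is to pass repeatedly from an ideal $I$ to $(I:x)$ and $(I,x)$. Each such step splits the monomial basis of $S/I$, so the procedure ends in a Stanley decomposition. For $S/I(G)$, inequality (\ref{dag}) asks whether some decomposition accounts for the depth. For $J(G)$, it asks whether some decomposition of $S/I(G)$ accounts for the regularity, as conjectured by Soleyman Jahan \cite{sj}.

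Duval, Goeckner, Klivans and Martin \cite{dgkm} disproved (\ref{dag}) for quotient rings. They found a Cohen--Macaulay simplicial complex which is not partitionable, and its face ring satisfies $\sdepth=\depth-1$. A balanced example was given in \cite{jv}. To the best of our knowledge, the following problems have remained open.
\begin{itemize}
\item[(a)] Does (\ref{dag}) hold for monomial \emph{ideals}, and is $\sdepth(S/I)\geq\depth(S/I)-1$ always true? Katth\"an \cite{ka} derived both statements from a conjecture on Betti posets.
\item[(b)] Do $I^s$ and $S/I^s$ satisfy (\ref{dag}) for $s\gg0$ (see \cite{sf2})? Seyed Fakhari \cite{sf1} proved this for $S/I(G)^s$.
\item[(c)] Is the order complex of a Cohen--Macaulay poset partitionable, as conjectured by Garsia \cite{ga}?
\item[(d)] Is $\sdepth(I)\geq\sdepth(S/I)$, as conjectured by Herzog \cite{he} (see also \cite{ky})?
\end{itemize}

We answer all of them in the negative, over every field. Our main result, Theorem \ref{main}, says that no linear function of the depth bounds the Stanley depth from below. For every $\varepsilon>0$, it gives monomial ideals $I_1$ and $I_2$ with
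$$\sdepth(I_1^s)<\varepsilon\depth(I_1^s)\quad\text{and}\quad\sdepth(S/I_2^s)<\varepsilon\depth(S/I_2^s)$$
for every $s\geq1$. The construction starts from one graph. In Theorem \ref{graph}, we find a graph $G$ such that $S/I(G)$ is Cohen--Macaulay, $\reg(I(G))=3$, and both $S/I(G)$ and $J(G)$ violate (\ref{dag}). Its independence complex is the order complex of a poset, and for disjoint copies of $G$ the two gaps grow linearly. It follows that (\ref{dag}) can fail for any prescribed number of ordinary and symbolic powers of an edge ideal (Corollary \ref{powers}). In Theorem \ref{herzog}, we find ideals with $\sdepth(I)\leq6$ and $\sdepth(S/I)$ arbitrarily large. The ideals of Theorems \ref{herzog} and \ref{main} are not squarefree, and we do not decide (\ref{dag}) for the module $I(G)$.

Several ideas come from earlier work. Gluing many copies of a relative complex, so that the shared faces are too few to matter, is the method of \cite{dgkm}, and Lemma \ref{fool} was suggested by a small relative complex in that paper. We glue along three subcomplexes at once, as in Davis's basic construction \cite{da}. Two-fold acyclic complexes with no partition into intervals of rank two, which we need as a starting point, were first found by Doolittle and Goeckner \cite{dg}. The resolution in Lemma \ref{hom} is a version of the one in \cite{hmy}. The counting and substitution arguments are modelled on fooling sets and lifting theorems in communication complexity (cf.\ \cite{gl}).

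\section{Preliminaries}\label{sec2}

This section fixes the notation, recalls four known facts, and defines two invariants and a substitution.

Let $V$ be a finite set and $S=\K[x_v:v\in V]$. For $A\subseteq B\subseteq V$, the \emph{interval} $C=[A,B]$ consists of the sets between $A$ and $B$, and its \emph{rank} is $\rk C=|B\setminus A|$. A nonempty family $\cP\subseteq2^V$ is \emph{convex} if it contains $[A,B]$ whenever it contains $A$ and $B$. Examples are simplicial complexes and \emph{filters}, that is, families closed under taking supersets. The monomials whose support belongs to $\cP$ span a quotient of two squarefree monomial ideals, which we denote by $\K[\cP]$. We write $\cP^c=\{V\setminus F:F\in\cP\}$. The power $\cP^r$ is a convex family on $r$ disjoint copies of $V$. Its intervals are the products of $r$ intervals of $\cP$, and $\K[\cP^r]=\K[\cP]^{\otimes r}$.

Let $G$ be a graph on $V$ and let $\Delta$ be the complex of its independent sets. Then $\K[\Delta]=S/I(G)$. The filter $\Delta^c$ consists of the vertex covers, so $\K[\Delta^c]=J(G)$. The disjoint union of $r$ copies of $G$ is denoted by $rG$, and its independence complex is $\Delta^r$. A monomial lies in the \emph{symbolic power} $I(G)^{(s)}$ if its degree in the variables of each vertex cover is at least $s$.

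We use the usual bounds for depth and regularity in exact sequences, together with the following facts.
\begin{itemize}
\item[(F1)] $\sdepth(\K[\cP])$ is the maximum of $\min_i|B_i|$ over all partitions of $\cP$ into intervals $[A_i,B_i]$ \cite{hvz}. A pure complex is \emph{partitionable} if it has such a partition in which every $B_i$ is a facet.
\item[(F2)] $\pd(J(G))=\reg(S/I(G))$, and $J(G)$ has a linear resolution if $S/I(G)$ is Cohen--Macaulay (Terai and Eagon--Reiner, see \cite[Section 8.1]{hh}).
\item[(F3)] Let $B_1,\ldots,B_m$ be the facets of a pure complex $\Delta$. Suppose that $A_i\subseteq B_i$ lies in no earlier facet, while $B_i\setminus\{v\}$ lies in an earlier facet for each $v\in A_i$. This is a \emph{shelling}, with \emph{restrictions} $A_i$. In this case the intervals $[A_i,B_i]$ partition $\Delta$, the ring $\K[\Delta]$ is Cohen--Macaulay, and $\reg(\K[\Delta])=\max_i|A_i|$ (see \cite[Section 8.2]{hh}).
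\item[(F4)] $\sdepth(S/I)\leq\sdepth(S/\sqrt I)$ for every monomial ideal $I$ \cite{ap}.
\end{itemize}

The shifts in the minimal multigraded free resolution of $\K[\cP]$ are squarefree, so we view them as subsets $W\subseteq V$. Put
$$\kappa(\cP)=\min\{|V\setminus W|:\ W\text{ is a shift in this resolution}\}.$$
By tensoring resolutions, we get $\kappa(\cP^r)=r\kappa(\cP)$.

All measures in this paper are nonnegative and finitely supported. A \emph{fractional partition} of $\cP$ assigns weights $t_C\geq0$ to the intervals $C\subseteq\cP$ so that $\sum_{C\ni F}t_C=1$ for every $F\in\cP$. Put
$$\rho(\cP)=\min_\mu\ \max_t\ \sum_Ct_C\,\mu(C)\rk C,$$
where $\mu$ runs over the probability measures on $\cP$ and $t$ over the fractional partitions. The inner maximum is continuous in $\mu$, and $\rho(\cP^c)=\rho(\cP)$.

Now let $\cP\subseteq2^{[n]}$ be convex and let $\cM^+\subseteq\cM$ be two sets. The \emph{pattern} of $(u_1,\ldots,u_n)\in\cM^n$ is $\{i:u_i\in\cM^+\}$. We denote by $\cP(\cM,\cM^+)$ the set of tuples whose pattern belongs to $\cP$. Two cases will occur.

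In the first case, $\cM=\Omega$ is a convex family and $\cM^+$ consists of its members of size at least $\theta$. The result is a convex family on $n$ copies of the ground set of $\Omega$, denoted by $\cP(\Omega,\theta)$. It is a simplicial complex if both $\cP$ and $\Omega$ are, and it is a filter if both are.

In the second case, $\cM$ is the set of monomials of $R=\K[y_1,\ldots,y_L]$ and $\cM^+$ consists of those of degree at least $d\geq1$. The tuples are then monomials of $R^{\otimes n}$, and they span a quotient of two monomial ideals, denoted by $M_{L,d}(\cP)$. It is a monomial ideal if $\cP$ is a filter, and it is the quotient of $R^{\otimes n}$ by a monomial ideal if $\cP$ is a simplicial complex.

\section{Main results}\label{sec3}

We first construct the graph of Theorem \ref{graph}. A series of lemmas then converts $\kappa$ into depth and $\rho$ into Stanley depth. The main step towards Theorem \ref{main} is Proposition \ref{comp}, which allows us to make $\rho/\kappa$ as small as we wish.

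Let $\Pi$ be the poset on $14$ elements with the following cover relations, where the subscript is the rank:
\begin{gather*}
a_1<a_2,p_2,z_2;\qquad p_1<p_2,q_2;\qquad z_1<q_2,z_2;\\
a_2<p_3,q_3,z_3;\qquad p_2<b_3,p_3,q_3;\qquad q_2<b_3,q_3;\qquad z_2<b_3,z_3;\\
b_3<b_4;\qquad p_3<q_4,z_4;\qquad q_3<b_4,q_4;\qquad z_3<b_4,z_4.
\end{gather*}
The letters carry indices from $\{i,j,k\}$: the letter $a$ carries $i$, the letter $p$ carries $i,j$, the letter $q$ carries $j,k$, the letter $b$ carries $k$, and $z$ carries none. A chain is \emph{full} if its elements together carry all three indices.

We write a maximal chain as a word, so that $apqb$ means $a_1<p_2<q_3<b_4$. There are $28$ maximal chains. The underlining will be used below. Those which are not full are
\begin{equation}\label{nonfull}
\begin{gathered}
zzzz,\ \ zzz\un b,\ \ zz\un bb,\ \ \un azzz,\ \ a\un azz,\ \ \un azz\un b,\ \ \un az\un bb,\\
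a\un az\un b,\ \ aa\un pz,\ \ a\un ppz,\ \ \un pppz,\ \ z\un qbb,\ \ zq\un qb,\ \ zqq\un q,
\end{gathered}
\end{equation}
and the full ones are
\begin{equation}\label{full}
\begin{gathered}
apqb,\ \ apq\un q,\ \ ap\un bb,\ \ ap\un pq,\ \ a\un aqb,\ \ a\un aq\un q,\ \ a\un a\,\un pq,\\
\un ppqb,\ \ \un ppq\un q,\ \ \un pp\un bb,\ \ \un pp\un pq,\ \ p\un qqb,\ \ p\un qq\un q,\ \ p\un q\,\un bb.
\end{gathered}
\end{equation}

Fix an integer $N\geq1$. A \emph{lift} of an element or of a chain of $\Pi$ is obtained by giving each index that it carries a value in $[N]$. Let $\Pi_N$ be the set of lifts of the elements of $\Pi$. A lift of $y$ covers a lift of $x$ when $y$ covers $x$ in $\Pi$ and the two lifts agree on their common indices.

In each of the $28$ words, the letters carrying a given index are consecutive. Hence the maximal chains of $\Pi_N$ are exactly the lifts of these words, and the chains of $\Pi_N$ are the lifts of the chains of $\Pi$. Let $\Delta$ be the complex of chains of $\Pi_N$, and let $\Sigma\subseteq\Delta$ consist of the lifts of the chains which are not full.

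\begin{lem}\label{cm}
The ring $\K[\Delta]$ is Cohen--Macaulay of dimension $4$ and regularity $2$. Moreover, $|\Sigma|\leq224N^2$ and
$$\sum_{F\in\Delta\setminus\Sigma}x^{|F|}=14N^3x^2(1+x)^2.$$
\end{lem}

\begin{proof}
Each of the lists (\ref{nonfull}) and (\ref{full}), in the given order, is a shelling of the complex which it generates, with the underlined sets as restrictions. Indeed, the underlined part of a word occurs in no earlier word of its list, and deleting one underlined letter gives a part of an earlier word.

Let $\Delta'$ be the complex generated by (\ref{full}). A face of $\Delta'$ is not full if and only if its letters lie in one of the sets $\{a,p\}$, $\{a,b\}$, $\{b,q\}$. These faces form the complex $\Gamma$ with facets
$$p_1p_2p_3,\ \ a_1p_2p_3,\ \ a_1a_2p_3,\ \ a_1a_2b_4,\ \ a_1b_3b_4,\ \ q_2b_3b_4,\ \ q_2q_3b_4,\ \ q_2q_3q_4.$$
This order is a shelling in which each step adds one new vertex. So $\K[\Gamma]$ has depth $3$ and regularity $1$, while $\K[\Delta']$ has depth $4$ and regularity $2$. The family $\cQ=\Delta'\setminus\Gamma$ consists of all full chains of $\Pi$. The exact sequence
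$$0\longrightarrow\K[\cQ]\longrightarrow\K[\Delta']\longrightarrow\K[\Gamma]\longrightarrow0$$
gives $\depth(\K[\cQ])\geq4$ and $\reg(\K[\cQ])\leq2$. Counting faces with the two shellings, we find that $\sum_{F\in\cQ}x^{|F|}$ equals
$$(1+x)^4+6x(1+x)^3+7x^2(1+x)^2-(1+x)^3-7x(1+x)^2=14x^2(1+x)^2.$$

Every facet of $\Gamma$ lies in a word of (\ref{nonfull}). Therefore $\Sigma$ is generated by the lifts of these $14$ words, and $|\Sigma|\leq14\cdot16N^2$. In each word of (\ref{nonfull}), the underlined letters carry all the indices of the word. So a lift of the underlined part lies in only one lift of that word. Listing all lifts of the first word, then all lifts of the second, and so on, we obtain a shelling of $\Sigma$. Thus $\K[\Sigma]$ has depth $4$ and regularity $2$.

Finally, $\Delta\setminus\Sigma$ is the disjoint union of $N^3$ copies of $\cQ$, one for each value of $(i,j,k)$, and faces from different copies are incomparable. So the kernel of $\K[\Delta]\to\K[\Sigma]$ is a direct sum of $N^3$ copies of $\K[\cQ]$, with the variables outside a copy acting on it as zero. It follows that $\depth(\K[\Delta])=4$ and $\reg(\K[\Delta])\leq2$. The $h$-polynomial of $\Delta$ is that of $\Sigma$ plus $14N^3x^2$. It has degree two, so the regularity equals $2$.
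\end{proof}

\begin{lem}\label{fool}
There is a set $\cF\subseteq\Delta\setminus\Sigma$ of $15N^3$ faces such that every interval $[A,B]\subseteq\Delta$ contains at most two members of $\cF$, and at most one if $A\notin\Sigma$.
\end{lem}

\begin{proof}
Consider the full chains
$$T_0=a_2q_3b_4,\qquad T_1=a_1q_3b_4,\qquad T_2=a_1p_2b_4,\qquad T_3=a_1p_2b_3.$$
The word $aaqb$ contains $T_0$ and $T_1$, the word $apqb$ contains $T_1$ and $T_2$, and the word $apbb$ contains $T_2$ and $T_3$. There are no other inclusions of these chains in words. Let $\cF$ consist of the lifts of $T_0,\ldots,T_3$ and of the remaining $11$ words of (\ref{full}).

A facet of $\Delta$ contains at most two members of $\cF$. If it contains two, then their intersection is a lift of $q_3b_4$, $a_1b_4$ or $a_1p_2$, and so it belongs to $\Sigma$. If both members lie in $[A,B]$, then $A$ is contained in this intersection.
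\end{proof}

\begin{rem}
Suppose that $\Delta$ is partitionable. The $4N^3$ lifts of $T_0,\ldots,T_3$ lie in the intervals of only $3N^3$ facets. An interval containing two of them also contains one of the $3N^2$ lifts of $q_3b_4$, $a_1b_4$, $a_1p_2$. Hence $4N^3\leq3N^3+3N^2$, that is, $N\leq3$. So the Cohen--Macaulay poset $\Pi_4$, which has $116$ elements, is a counterexample to Garsia's conjecture.
\end{rem}

From now on, $N$ is a fixed and sufficiently large integer. Let $G$ be the graph on $\Pi_N$ whose edges are the incomparable pairs. Its independence complex is $\Delta$.

\begin{thm}\label{graph}
Let $r\geq1$ and $H=rG$. Then $S/I(H)$ is Cohen--Macaulay of dimension $4r$ and regularity $2r$, and
$$\sdepth(S/I(H))\leq\depth(S/I(H))-\frac r{128},$$
$$\sdepth(J(H))\leq\depth(J(H))-\frac r{128}.$$
\end{thm}

\begin{proof}
The first assertion follows from Lemma \ref{cm} by taking tensor products. Set $\ell=1/64$ and define two measures on $\Delta$. For $F\notin\Sigma$, put $\nu_1(F)=\ell^{4-|F|}$ and $\nu_2(F)=\ell^{|F|-2}$. For $F\in\Sigma$, put $\nu_1(F)=\nu_2(F)=2\ell^{-2}$. By Lemma \ref{cm}, both have total mass
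$$14N^3(1+\ell)^2+O(N^2)\leq14.5N^3.$$
Every interval $C=[A,B]$ of $\Delta$ satisfies
$$\nu_1(C)\geq\ell^{4-|B|}\,|C\cap\cF|\quad\text{and}\quad\nu_2(C)\geq\ell^{|A|-2}\,|C\cap\cF|.$$
Indeed, if $A\in\Sigma$, then the mass of $A$ suffices. Otherwise $|C\cap\cF|\leq1$ by Lemma \ref{fool}, and the masses of $B$ and of $A$, respectively, suffice. For the product measures and an interval $C=[A,B]$ of $\Delta^r$, we obtain
$$\nu_1^r(C)\geq\ell^{4r-|B|}\,|C\cap\cF^r|\quad\text{and}\quad\nu_2^r(C)\geq\ell^{|A|-2r}\,|C\cap\cF^r|.$$

Take a partition of $\Delta^r$ into intervals $[A,B]$. Suppose either that $|B|\geq4r-g$ for all of them, or that $|A|\leq2r+g$ for all of them. Summing the corresponding inequality gives $(14.5N^3)^r\geq\ell^g(15N^3)^r$. Thus $64^g\geq(30/29)^r$, and $g\geq r/128$.

By (F1), the first alternative gives the bound for $S/I(H)$. For the cover ideal, let $n$ be the number of vertices of $H$. By (F2), $\depth(J(H))=n-2r$. Complementation turns a partition of $(\Delta^r)^c$ whose upper ends have size at least $n-2r-g$ into a partition of $\Delta^r$ with $|A|\leq2r+g$. So the second alternative gives the bound for $J(H)$.
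\end{proof}

\begin{cor}\label{powers}
For all integers $s,g\geq1$, there is a graph $H$ such that $\depth(M)-\sdepth(M)\geq g$ for each of the modules $M=S/I(H)^t$ and $M=S/I(H)^{(t)}$ with $1\leq t\leq s$.
\end{cor}

\begin{proof}
Let $H=rG$ with $r\geq128(g+4s)$. By (F4) and Theorem \ref{graph}, we have $\sdepth(M)\leq4r-r/128$.

The largest $h$ for which a given monomial lies in $I(H)^h$ is additive over the copies of $G$. Hence
$$I(H)^h/I(H)^{h+1}=\bigoplus_{h_1+\cdots+h_r=h}\ \bigotimes_{i=1}^rI(G)^{h_i}/I(G)^{h_i+1},$$
and the same holds for symbolic powers. In each summand, at least $r-h$ factors equal $\K[\Delta]$, so its depth is at least $4(r-h)$. Therefore $\depth(M)\geq4(r-s)$.
\end{proof}

The next lemma contains all that the rest of the paper needs to know about $\Delta$.

\begin{lem}\label{base}
If $\cP=\Delta$ or $\cP=\Delta^c$, then $\kappa(\cP)\geq2$ and $\rho(\cP)<1.95$.
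\end{lem}

\begin{proof}
Let $n=|\Pi_N|$. The ring $\K[\Delta]$ has projective dimension $n-4$ and regularity $2$. By (F2), the ideal $\K[\Delta^c]=J(G)$ has an $(n-4)$-linear resolution of length $2$. In both cases all shifts have size at most $n-2$.

Define a measure $w$ on $\Delta$ by adding mass $1$ at each member of $\cF$, mass $1$ at each facet outside $\Sigma$, and mass $8$ at each face of $\Sigma$. We claim that $|C\cap\cF|\rk C\leq w(C)$ for every interval $C=[A,B]$. If $A\in\Sigma$, the left side is at most $8$. If $A\notin\Sigma$, then $|A|\geq2$ and $|C\cap\cF|\leq1$. So $\rk C\leq2$, with equality only if $B$ is a facet outside $\Sigma$, and the claim follows.

Let $\mu$ be the uniform probability measure on $\cF$. For every fractional partition $t$,
$$\sum_Ct_C\,\mu(C)\rk C\leq\frac{w(\Delta)}{15N^3}=\frac{29}{15}+O(1/N)<1.95.\qedhere$$
\end{proof}

\begin{lem}\label{hom}
Let $\cP\subseteq2^{[n]}$ and $\Omega$ be convex families. Then
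\begin{itemize}
\item[(i)] $\kappa(\cP(\Omega,\theta))\geq\kappa(\cP)\kappa(\Omega)$, provided that $\cP(\Omega,\theta)$ is nonempty;
\item[(ii)] $\depth(M_{L,d}(\cP))\geq L\kappa(\cP)$.
\end{itemize}
\end{lem}

\begin{proof}
In (i), let $E=\K[\Omega]$ and let $E^+$ be the submodule spanned by the monomials whose support has size at least $\theta$. In (ii), let $E=R$ and $E^+=(y_1,\ldots,y_L)^d$. Let $M$ be $\K[\cP(\Omega,\theta)]$ or $M_{L,d}(\cP)$, respectively. For $W\subseteq[n]$, put
$$E_W=\bigotimes_{i\in W}E^+\otimes\bigotimes_{i\notin W}E\subseteq E^{\otimes n}.$$

Take the minimal multigraded free resolution of $\K[\cP]$. Replace each summand with shift $W$ by $E_W$. Replace each matrix entry $c\prod_{i\in W\setminus W'}x_i$ by $c$ times the inclusion $E_W\subseteq E_{W'}$, and the augmentation by the corresponding multiples of the natural maps $E_W\to M$. In the multidegree of a monomial of $E^{\otimes n}$ with pattern $\sigma$, the resulting sequence is the part of the original one in the squarefree degree $\sigma$. In all other multidegrees it is zero. So we obtain a finite exact sequence
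$$0\longrightarrow D_p\longrightarrow\cdots\longrightarrow D_0\longrightarrow M\longrightarrow0,$$
where $D_h$ is a direct sum of modules $E_W$ with $h\leq|W|\leq n-\kappa(\cP)$.

(i) Each shift in the minimal resolution of $M$ is a shift in that of one of these $E_W$. At least $\kappa(\cP)$ tensor factors of $E_W$ equal $\K[\Omega]$, and in each of them the shift omits at least $\kappa(\Omega)$ variables.

(ii) Since $\depth(E^+)=1$, we have $\depth(E_W)=|W|+L(n-|W|)$. Thus $\depth(D_h)\geq h+L\kappa(\cP)$ for all $h$, and the assertion follows.
\end{proof}

The following averaging lemma will be used twice.

\begin{lem}\label{avg}
Let $\cP\subseteq2^{[n]}$ be convex and let $\eta>0$. There is $\delta>0$ with the following property.

Let $\alpha_0$ and $\alpha_1$ be probability measures on a set $\cM$, supported in $\cM\setminus\cM^+$ and in $\cM^+$, respectively. Let $\beta$ be a measure on $\cM$ of total mass at most $\delta$. Call a subset $D\subseteq\cM$ \emph{balanced} if $|\alpha_1(D)-\alpha_0(D)|\leq\beta(D)$. Then there is a probability measure $\mu'$ on $\cP(\cM,\cM^+)$, which is a convex combination of $n$-fold products of $\alpha_0$ and $\alpha_1$, such that
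$$\sum_Ct_C\,\mu'(C)\,|\{i:C_i\text{ is balanced}\}|\leq\rho(\cP)+\eta$$
for every finite family of sets $C=C_1\times\cdots\times C_n\subseteq\cP(\cM,\cM^+)$ with weights $t_C\geq0$ which add up to one at each point of $\cP(\cM,\cM^+)$.
\end{lem}

\begin{proof}
For $\sigma\subseteq[n]$, let $\alpha_\sigma$ be the product measure with factor $\alpha_1$ for $i\in\sigma$ and $\alpha_0$ for $i\notin\sigma$. Let $\mu$ attain the minimum in the definition of $\rho(\cP)$, and put $\mu'=\sum_{\sigma\in\cP}\mu(\sigma)\alpha_\sigma$. For $W\subseteq[n]$, put $f_W(\sigma)=\sum t_C\,\alpha_\sigma(C)$, summed over those $C$ whose set of balanced coordinates is $W$. The quantity to be bounded is
\begin{equation}\label{quantity}
\sum_{\sigma\in\cP}\mu(\sigma)\sum_W|W|\,f_W(\sigma).
\end{equation}

The functions $f_W$ are nonnegative, and their sum is the indicator function of $\cP$. If $i\in W\setminus\sigma$, then
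$$|f_W(\sigma\cup\{i\})-f_W(\sigma)|\leq\sum_Ct_C\,\beta'(C)\leq\delta,$$
where $\beta'$ is obtained from $\alpha_\sigma$ by replacing its $i$-th factor by $\beta$.

Suppose that no $\delta$ works. Letting $\delta\to0$ along a suitable sequence, we obtain limit functions $f_W\geq0$ with the same sum, such that $f_W$ does not depend on the coordinates in $W$ and (\ref{quantity}) is at least $\rho(\cP)+\eta$. The weights $t_{[A,A\cup W]}=f_W(A)$, for $A\cap W=\emptyset$, then form a fractional partition of $\cP$. For this partition, (\ref{quantity}) equals $\sum_Ct_C\,\mu(C)\rk C\leq\rho(\cP)$, a contradiction.
\end{proof}

\begin{lem}\label{sd}
Let $\cP\subseteq2^{[n]}$ be convex and let $L\geq2$. For all $d\gg0$,
$$\sdepth(M_{L,d}(\cP))\leq n+L\lfloor\rho(\cP)\rfloor.$$
\end{lem}

\begin{proof}
Let $m(h)=\binom{h+L-1}{L-1}$, and let $\pi_h$ be the uniform probability measure on the $m(h)$ monomials of degree $h$ in $R$. Set $\alpha_0=\pi_{d-1}$ and $\alpha_1=\pi_d$.

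Let $D$ be the set of monomials of $u\K[Z]\subseteq R$, where $|Z|\geq2$. The number $c(h)$ of its members of degree $h$ is a nondecreasing and convex function of $h\in\mathbb Z$. Hence $0\leq c(d)-c(d-1)\leq c(2d)/d$. As $m(2d)\leq2^Lm(d)$ and $1-m(d-1)/m(d)\leq L/d$, we get
$$|\alpha_1(D)-\alpha_0(D)|\leq\frac{2^L}d\,\pi_{2d}(D)+\frac Ld\,\pi_{d-1}(D).$$
The right side defines a measure $\beta$ whose mass tends to zero as $d\to\infty$, and every such $D$ is balanced.

Choose $\eta>0$ with $\lfloor\rho(\cP)+\eta\rfloor=\lfloor\rho(\cP)\rfloor$ and take $d\gg0$. A Stanley decomposition of $M_{L,d}(\cP)$ partitions its monomials into product sets. Apply Lemma \ref{avg} with all weights equal to one. Some summand then has at most $\lfloor\rho(\cP)\rfloor$ balanced coordinates. It uses at most $L$ variables in each of these coordinates, and at most one in each of the others.
\end{proof}

These lemmas already settle Herzog's conjecture.

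\begin{thm}\label{herzog}
For every $L\geq2$, there is a monomial ideal $I$ in a polynomial ring $S$ with $\sdepth(I)\leq6$ and $\sdepth(S/I)\geq L$.
\end{thm}

\begin{proof}
Let $\Lambda$ be the complex on $[6]$ with facets $13,14,23,24,34,5,6$, and put $I=M_{L,d}(\Lambda^c)$ with $d\gg0$. The only intervals of positive rank containing the face $5$ or the face $6$ are $[\emptyset,5]$ and $[\emptyset,6]$, and their weights in a fractional partition add up to at most one. The uniform measure on these two faces gives $\rho(\Lambda)\leq1/2$. So $\sdepth(I)\leq6$ by Lemma \ref{sd}.

We now partition the nonfaces of $\Lambda$ into intervals of rank one. Pair each nonface $F$ not containing $1$ with $F\cup\{1\}$. This leaves $12,15,16,123,124,134$ unpaired. Discard the four pairs given by $F=35,345,26,246$, and add
\begin{gather*}
[12,123],\quad[15,135],\quad[35,345],\quad[134,1345],\\
[16,126],\quad[26,246],\quad[124,1246].
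\end{gather*}
Taking complements, we get a partition of $2^{[6]}\setminus\Lambda^c$ into intervals of rank one. These are the patterns of the monomials outside $I$. The monomials whose pattern lies in one such interval span a tensor product of one copy of $R$ and five copies of $(y_1,\ldots,y_L)^d$ or $R/(y_1,\ldots,y_L)^d$. Arbitrary Stanley decompositions of the last five factors now give $\sdepth(S/I)\geq L$.
\end{proof}

We need one elementary estimate for the main step.

\begin{lem}\label{smooth}
Let $X$ be a sum of independent integer-valued random variables. Suppose that at least $z>0$ of them take two consecutive values, each with probability at least $\gamma>0$. Then for every integer $h$,
$$|\Pr(X=h)-\Pr(X=h-1)|\leq\frac1{\gamma z}.$$
\end{lem}

\begin{proof}
For $|\phi|\leq\pi$, the characteristic function of each of these summands has absolute value at most $1-2\gamma(1-\cos(\phi/2))\leq e^{-\gamma\phi^2/5}$. By Fourier inversion, the difference is at most
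$$\frac1{2\pi}\int_{-\pi}^\pi|\phi|\,e^{-\gamma z\phi^2/5}\,d\phi\leq\frac5{2\pi\gamma z}.\qedhere$$
\end{proof}

\begin{prop}\label{comp}
Let $\cP\subseteq2^{[n]}$ and $\Omega$ be convex families, and suppose that $\Omega$ contains an interval of rank one. Let $\rho(\cP)<\lambda_0$ and $\rho(\Omega)<\lambda$. For every $r\gg0$, there is an integer $\theta$ such that $\Omega^r$ has members of sizes $\theta-1$ and $\theta$, and
$$\rho(\cP(\Omega^r,\theta))<\lambda_0\lambda r.$$
\end{prop}

\begin{proof}
Let $m$ be the size of the ground set of $\Omega$. Fix $\eta>0$ with $(\rho(\cP)+\eta)\lambda+n\eta<\lambda_0\lambda$, and fix $\lambda_1$ with $\rho(\Omega)<\lambda_1<\lambda$. By continuity, there is a probability measure $\mu$ on $\Omega$ with $\gamma=\min_{F\in\Omega}\mu(F)>0$, such that $\sum_Dt_D\,\mu(D)\rk D\leq\lambda_1$ for all fractional partitions of $\Omega$. The constants implied below do not depend on $r$.

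\medskip
\noindent\textbf{Claim 1.} There is a measure $\omega_r$ on $\Omega^r$, whose total mass is exponentially small in $r$, such that $\mu^r(D)\leq\omega_r(D)$ for every interval $D\subseteq\Omega^r$ with $\rk D>\lambda r$.

\emph{Proof of the claim.} By linear programming duality, there is a function $w$ on $\Omega$ with $w(\Omega)\leq\lambda_1$ and $w(D)\geq\mu(D)\rk D$ for all intervals $D\subseteq\Omega$. The intervals of rank zero show that $w\geq0$. For $\tau>0$, put $c=(e^{\tau m}-1)/m$. Then $e^{\tau x}\leq1+cx$ for $0\leq x\leq m$. Choose $\tau$ so small that $c\lambda_1<\tau\lambda$, and let $\nu=\mu+cw$. We have
$$\nu(D)\geq\mu(D)e^{\tau\rk D}\quad\text{and}\quad\nu(\Omega)\leq1+c\lambda_1<e^{\tau\lambda}.$$
The first inequality passes to products of intervals. So $\omega_r=e^{-\tau\lambda r}\nu^r$ has the required properties.

\medskip
Write $D_h$ for the set of members of size $h$ in $D\subseteq\Omega^r$, and put $\pi(h)=\mu^r((\Omega^r)_h)$. By Chebyshev's inequality, there is $\theta$ with $1/\pi(\theta)=O(\sqrt r)$. Since $\Omega$ contains an interval of rank one, Lemma \ref{smooth} gives $|\pi(\theta)-\pi(\theta-1)|\leq1/(\gamma r)$. Hence also $1/\pi(\theta-1)=O(\sqrt r)$. Let $\alpha_0$ and $\alpha_1$ be the measure $\mu^r$ conditioned on the sizes $\theta-1$ and $\theta$, respectively.

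\medskip
\noindent\textbf{Claim 2.} There is a measure $\beta$ on $\Omega^r$ of total mass $O(r^{-1/2})$ for which every interval $D\subseteq\Omega^r$ with $\rk D\geq\eta r$ is balanced.

\emph{Proof of the claim.} The interval $D$ is a product of $r$ intervals of $\Omega$, and at least $\eta r/m$ of them have positive rank. Conditioned on $D$, the measure $\mu^r$ is still a product measure, and each of its factors gives mass at least $\gamma$ to every point of the corresponding interval. By Lemma \ref{smooth},
$$|\mu^r(D_\theta)-\mu^r(D_{\theta-1})|\leq\frac m{\gamma\eta r}\,\mu^r(D).$$
On the other hand,
$$\alpha_1(D)-\alpha_0(D)=\frac{\mu^r(D_\theta)-\mu^r(D_{\theta-1})}{\pi(\theta)}+\alpha_0(D)\,\frac{\pi(\theta-1)-\pi(\theta)}{\pi(\theta)}.$$
So we may take for $\beta$ a constant multiple of $r^{-1/2}(\mu^r+\alpha_0)$.

\medskip
Take $r\gg0$, and let $\mu'$ be the measure on $\cP(\Omega^r,\theta)$ given by Lemma \ref{avg}. Let $t$ be a fractional partition of this family. Each of its intervals is a product $C=C_1\times\cdots\times C_n$ of intervals of $\Omega^r$. Let $b(C)$ be the number of balanced factors, and let $b'(C)$ be the number of factors of rank greater than $\lambda r$. By Claim 2,
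$$\rk C\leq n\eta r+\lambda r\,b(C)+mr\,b'(C).$$
Lemma \ref{avg} gives $\sum_Ct_C\,\mu'(C)\,b(C)\leq\rho(\cP)+\eta$.

If $\rk C_i>\lambda r$, then by Claim 1 both $\alpha_0(C_i)$ and $\alpha_1(C_i)$ are at most $O(\sqrt r)\,\omega_r(C_i)$. Replace the $i$-th factor by $\omega_r$ in each product measure occurring in $\mu'$. Since the weights $t_C$ add up to at most one at every point of $(\Omega^r)^n$, we get
$$\sum_Ct_C\,\mu'(C)\,b'(C)\leq O(\sqrt r)\,\omega_r(\Omega^r)=o(1).$$
Altogether, and uniformly in $t$,
$$\sum_Ct_C\,\mu'(C)\rk C\leq\big(n\eta+\lambda(\rho(\cP)+\eta)+o(1)\big)r.$$
This is less than $\lambda_0\lambda r$ for $r\gg0$.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
For every $\varepsilon>0$, there are monomial ideals $I_1\subset S_1$ and $I_2\subset S_2$ in polynomial rings over $\K$, such that for every $s\geq1$,
$$\sdepth(I_1^s)<\varepsilon\depth(I_1^s)\quad\text{and}\quad\sdepth(S_2/I_2^s)<\varepsilon\depth(S_2/I_2^s).$$
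\end{thm}

\begin{proof}
We may assume that $\varepsilon<1$. Let $\cP$ be the filter $\Delta^c$ or the simplicial complex $\Delta$. We construct families $\Omega_1,\Omega_2,\ldots$ of the same kind as $\cP$, each with at least two members, such that
$$\rho(\Omega_h)<(0.975)^h\,\kappa(\Omega_h).$$
By Lemma \ref{base}, we can take $\Omega_1=\cP$. Suppose that $\Omega_h$ is given. Being a filter or a complex with at least two members, it contains an interval of rank one. Apply Proposition \ref{comp} with $\lambda_0=1.95$ and $\lambda=(0.975)^h\kappa(\Omega_h)$, and put $\Omega_{h+1}=\cP(\Omega_h^r,\theta)$. Every member of $\cP$ occurs as a pattern, so $\Omega_{h+1}$ has at least two members. Lemmas \ref{base} and \ref{hom}(i) give $\kappa(\Omega_{h+1})\geq2r\kappa(\Omega_h)$. Therefore
$$\rho(\Omega_{h+1})<1.95\,(0.975)^h\,r\,\kappa(\Omega_h)\leq(0.975)^{h+1}\kappa(\Omega_{h+1}).$$

Choose $\Omega=\Omega_h$ with $\rho(\Omega)<\varepsilon\kappa(\Omega)/2$, and let $n$ be the size of its ground set. Choose $L\geq2$ with $n+2\leq\varepsilon L\kappa(\Omega)/2$, and put $M=M_{L,d}(\Omega)$ with $d\gg0$. Lemmas \ref{sd} and \ref{hom}(ii) yield
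\begin{equation}\label{gap}
\sdepth(M)+2\leq n+2+L\rho(\Omega)<\varepsilon L\kappa(\Omega)\leq\varepsilon\depth(M).
\end{equation}
There is a nonzero proper monomial ideal $\mathfrak a$ in a polynomial ring $S$ such that $M=\mathfrak a$ if $\cP=\Delta^c$, and $M=S/\mathfrak a$ if $\cP=\Delta$.

It remains to pass to powers. With two new variables $u$ and $v$, put
$$T=S[u,v]\quad\text{and}\quad I=(u^2,v^2)+uv\,\mathfrak a\subset T.$$
Since $(uv)^2\in(u^2,v^2)^2$, we have $I^s=(u^2,v^2)^s+uv(u^2,v^2)^{s-1}\mathfrak a$. Thus $I^s=\bigoplus_{i,j}u^iv^j\,\mathfrak a_{ij}$, where $\mathfrak a_{ij}=S$ if $\lfloor i/2\rfloor+\lfloor j/2\rfloor\geq s$, where $\mathfrak a_{ij}=\mathfrak a$ if $i$ and $j$ are odd with $i+j=2s$, and where $\mathfrak a_{ij}=0$ otherwise. As an $S$-module, $T/I^s$ is therefore a finite direct sum of copies of $S$ and of at least one copy of $S/\mathfrak a$. Consequently,
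$$\depth(T/I^s)=\depth(S/\mathfrak a)\quad\text{and}\quad\depth(I^s)=\depth(\mathfrak a).$$

Restrict a Stanley decomposition of $I^s$, or of $T/I^s$, to the monomials of bidegree $(1,2s-1)$ in $u$ and $v$. This gives a Stanley decomposition of $\mathfrak a$, or of $S/\mathfrak a$, in which each surviving summand has lost at most two variables. Hence
$$\sdepth(I^s)\leq\sdepth(\mathfrak a)+2\quad\text{and}\quad\sdepth(T/I^s)\leq\sdepth(S/\mathfrak a)+2.$$
By (\ref{gap}), the choice $\cP=\Delta^c$ gives $I_1=I$, and the choice $\cP=\Delta$ gives $I_2=I$.
\end{proof}

\end{document}
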